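# Ising Model Estimation at the Minimax Rate in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Learning an Ising model in total variation means recovering its distribution from independent observations. With $p$ parameters and $n$ observations the minimax rate is $\sqrt{p/n}$, but the estimator known to attain it in general is not computationally efficient. We construct a polynomial-time estimator with this rate for models of bounded width, on every graph and at every fixed temperature. It combines two rounds of logistic regression with two closed-form corrections. To reach accuracy $\varepsilon$ on $d$ spins, it needs $O(d^2/\varepsilon^2)$ observations when the graph is unknown, and $O(d/\varepsilon^2)$ on a known graph of bounded degree. Both orders are optimal. For the Sherrington–Kirkpatrick model at any fixed temperature, $(d/\varepsilon)^{2+o(1)}$ observations suffice. The proof bounds the Bregman divergence of the log-partition function on average, and requires no mixing assumption.

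## 1 Introduction

The Ising model is the exponential family on $\{-1,1\}^d$ whose sufficient statistics are the spins and their products along the edges of a graph. It is a basic model of dependent binary data in physics, biology and network analysis.

Consider a graph with $m$ edges, so that there are $p=d+m$ parameters. Devroye et al. (2020) proved that, with $n$ independent observations,

$$
\inf_{\hat P}\sup_\theta\ \mathbb E\,\mathrm{TV}(\hat P,P_\theta)\asymp\min\Big(1,\sqrt{p/n}\Big).\tag{1}
$$

Their upper bound uses a minimum distance estimate, for which no efficient implementation is known. Maximum likelihood has similar difficulties. At low temperature, it is NP-hard to approximate the partition function, even on graphs of bounded degree (Sly and Sun, 2012). Recovering the parameters from the sufficient statistics is also hard (Montanari, 2015). The question is whether (1) can nevertheless be attained in polynomial time.

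Optimal or nearly optimal efficient methods exist for trees (Daskalakis and Pan, 2021; Bhattacharyya et al., 2021). Pseudo-likelihood has good guarantees under functional inequalities that hold at high temperature (Koehler et al., 2023; Anari et al., 2024). At arbitrary temperature, the parameters can be estimated entrywise when the interactions at each vertex have bounded $\ell_1$ norm, a condition called *bounded width* (Bresler, 2015; Vuffray et al., 2016; Klivans and Meka, 2017; Wu et al., 2019). Gaitonde and Mossel (2024) and Chandrasekaran and Klivans (2025) extended parameter estimation to spin glasses.

The closest work is by Daskalakis et al. (2025). They analyse pseudo-likelihood in total variation for two classes: models of bounded width, and models of bounded operator norm that satisfy a modified log-Sobolev inequality. To our knowledge, no earlier polynomial-time guarantee uses fewer than order $d^3$ observations for the whole bounded-width class, or for the Sherrington–Kirkpatrick model at low temperature. The rate (1) calls for $d^2$.

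The obstacle is the curvature of the log-partition function. When several phases coexist, its Hessian can have an eigenvalue of order $p$. Errors of size $n^{-1/2}$ in each parameter may then change the weights of the phases substantially, unless $n$ is of order $p^2$.

We show that (1) is attained in polynomial time for every graph and every fixed width. Part of our proof resembles the analysis of exponential family matrix completion by Lafond (2015). He writes the Kullback–Leibler risk as a Bregman divergence. When the sampling scheme is known, he also modifies the likelihood so that the noise enters through a centered average, which is then controlled by convexity and Bernstein's inequality.

His log-partition function is an explicit sum over entries, whereas ours cannot be evaluated. We apply a similar convexity argument to the conditional law of each spin. We then correct the result so that the error in the *energy of each configuration* is a sum of centered averages, up to a small remainder. Such errors have a small expected Bregman divergence, whatever the curvature.

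The correction uses three known devices: the screening weights of Vuffray et al. (2016), doubly robust estimation of an odds ratio (Tchetgen Tchetgen et al., 2010), and the fitting of two nuisance functions on separate samples (Newey and Robins, 2018). Our task is to control the joint effect of all $p$ corrected parameters when $n$ is only of order $p$.

Section 2 contains the model, a general risk bound, the estimator and a lower bound. Section 3 proves these results, using lemmas that are established in the appendices.

### Notation

For a measure $P$ and a function $F$ on $\{-1,1\}^d$, $PF$ or $P[F]$ is the integral of $F$. The norm $\|F\|$ is the $L^2$ norm under the true distribution, and $\|F\|_\infty$ is the supremum norm. The symbols $\mathbb P,\mathbb E$ refer to the observations. We write $x^{(l)}$ for $x$ with spin $l$ flipped, and

$$
\partial_lF(x)=\tfrac12x_l\big(F(x)-F(x^{(l)})\big),\qquad \mathcal E(F)=\sum_l\|\partial_lF\|^2 .
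$$

The function $\partial_lF$ does not depend on $x_l$. For an edge $e=(i,j)$, $F^e$ is the uniform average of $F$ over the four values of $(x_i,x_j)$.

The letters $c,C$ denote positive numerical constants. Given the parameter $\gamma\ge1$ introduced below, $a\lesssim b$ means $a\le e^{C\gamma}b$, and $a=O(b)$ means $|a|\lesssim b$.

## 2 Main results

### 2.1 Model Specification

Let $E$ be a known set of $m$ edges on $[d]$, each written $e=(i,j)$ with $i<j$. If the graph is unknown, take all pairs. A parameter is $\theta=(b,J)$, where $b\in\mathbb R^d$ and $J$ is a symmetric matrix supported on the edges. Put

$$
H_\theta(x)=\sum_ib_ix_i+\sum_{(i,j)\in E}J_{ij}x_ix_j,\qquad P_\theta(x)=e^{H_\theta(x)-A(\theta)} .
$$

We observe $4n$ independent draws from $P=P_\theta$, divided into four blocks of size $n$. The empirical measure of block $k$ is $P_n^{(k)}$. The Kullback–Leibler divergence is the Bregman divergence of $A$:

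$$
\mathrm{KL}(P\|P_{\hat\theta})=\Lambda(H_{\hat\theta}-H_\theta),\qquad \Lambda(W):=\log Pe^{W}-PW.\tag{2}
$$

The local field at $i$ is $h_i(x)=b_i+\sum_jJ_{ij}x_j$. Given the other spins, $x_i$ follows a natural exponential family with parameter $h_i$ and mean $\tanh h_i$. The *width* of the model is $\max_i\|h_i\|_\infty=\max_i(|b_i|+\sum_j|J_{ij}|)$.

The field $h_i$ belongs to the space $\mathcal F_i$ of affine functions of the neighbours of $i$. This space has dimension $q_i=1+\deg(i)$, and $\sum_iq_i\le2p$. A vertex is *heavy* if $q_i>n^{7/8}$, and *light* otherwise.

Our assumptions involve a known $\gamma\ge1$.

**H1.** The operator norm of $J$ is at most $\gamma$.

**H2.** The set $\Omega=\{x:\max_i|h_i(x)|\le\gamma\}$ satisfies $P(\Omega^c)\le n^{-2}$.

**H3.** Every heavy vertex satisfies $\|h_i\|_\infty\le\gamma$.

**Remark 1.** All three hold when the width is at most $\gamma$. Assumption H3 is empty when $n\ge d^{8/7}$.

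### 2.2 General Risk Bound

The first result identifies the errors to which (2) is insensitive.

**Theorem 1.** *Suppose that, on an event $\mathcal G$ and for every $y\in\{-1,1\}^d$,*

$$
H_{\hat\theta}(y)-H_\theta(y)=\sum_{k=1}^4(P^{(k)}_n-P)\Psi_{k,y}+B(y).\tag{3}
$$

*Assume that each function $\Psi_{k,y}$ is determined by the blocks other than $k$, and always satisfies $\|\Psi_{k,y}\|_\infty\le L$ and $\|\Psi_{k,y}\|^2\le L$. If $n\ge10L$, then*

$$
\mathbb E\big[\mathbf 1_{\mathcal G}\,\mathrm{KL}(P\|P_{\hat\theta})\big]\le\frac{20L}{n}+\frac52\,\mathbb E\big[\mathbf 1_{\mathcal G}\|B\|_\infty^2\big].
$$

*Proof.* See Section 3.1.

### 2.3 Estimation in Polynomial Time

Define $G$ by $G(0)=G'(0)=0$ and $G''(u)=\operatorname{sech}^2(|u|\wedge\gamma)$. It equals $\log\cosh$ on $[-\gamma,\gamma]$ and is strongly convex on $\mathbb R$. Define also the truncation

$$
\varphi(u)=\int_0^u\min\big(1,(4\gamma+1-|t|)_+\big)\,dt,\qquad u\in[-\infty,\infty].
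$$

It is bounded by $5\gamma$ and equals the identity on $[-4\gamma,4\gamma]$. The functions $\varphi$, $\varphi'$ and $G''$ are 1-Lipschitz. The estimator $\hat\theta=(\hat b,\hat J)$ is built in three steps.

**Pilot fields.** Let $f_i$ minimize $P_n^{(1)}[G(f)-x_if]$ over $f\in\mathcal F_i$. If $i$ is heavy, add the constraint $\|f\|_\infty\le\gamma$, which is an $\ell_1$ constraint on the coefficients. Define $f_i'$ in the same way from block 2. Set $\hat h_i=\varphi(f_i)$ and $\hat h_i'=\varphi(f_i')$.

**Couplings.** For $e=(i,j)$, let $\omega_e=\exp\big(-x_i(\hat h_i)^e-x_j(\hat h_j')^e\big)$ and

$$
\hat J_e=\varphi\left(\frac12\log\frac{P_n^{(3)}[\omega_e\mathbf 1_{x_i=x_j}]}{P_n^{(3)}[\omega_e\mathbf 1_{x_i\ne x_j}]}\right).\tag{4}
$$

**External fields.** Let

$$
\hat b_i=P_n^{(4)}\Big[\hat h_i+\cosh^2(\hat h_i)\,(x_i-\tanh\hat h_i)-\sum_j\hat J_{ij}x_j\Big].\tag{5}
$$

**Theorem 2.** *Under H1, H2 and H3,*

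$$
\mathbb E\,\mathrm{TV}^2(P,P_{\hat\theta})\le\mathbb E\big[1\wedge\mathrm{KL}(P\|P_{\hat\theta})\big]\le e^{C\gamma}\,\frac pn .
$$

*The same bound holds for an approximation of $\hat\theta$ computable in time polynomial in $d$, $n$ and $e^\gamma$.*

*Proof.* See Section 3.2.

**Remark 2.** At fixed width, an expected total variation error $\varepsilon$ requires $O(p/\varepsilon^2)$ observations, with no logarithmic factor. This is $O(d^2/\varepsilon^2)$ for an unknown graph and $O(d/\varepsilon^2)$ for a known graph of bounded degree.

If the graph is unknown and the nonzero couplings are at least $\alpha$ in absolute value, it can first be recovered by the algorithm of Klivans and Meka (2017). This succeeds with probability $1-\varepsilon$ from $O(\alpha^{-4}\log(d/(\alpha\varepsilon)))$ further observations. Theorem 2 then applies with the true number of edges.

The assumptions also cover models whose width grows like $\sqrt d$.

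**Theorem 3.** *Let $\beta\ge1$ and fix $b\in[-\beta,\beta]^d$. Let $(J_{ij})_{i<j}$ be independent centered Gaussian variables of variance at most $\beta^2/d$. Use the complete graph and $\gamma=C_1(\beta^2+\beta\sqrt{\log n})$, with $C_1$ a large numerical constant. Averaging over $J$ and the observations,*

$$
\mathbb E\big[1\wedge\mathrm{KL}(P\|P_{\hat\theta})\big]\le e^{C(\beta^2+\beta\sqrt{\log n})}\,\frac{d^2}{n}.
$$

*Proof.* See Section 3.3.

For fixed $\beta$, the Sherrington–Kirkpatrick model is therefore learned from $(d/\varepsilon)^{2+o(1)}$ observations, including in its spin glass phase.

**Remark 3.** The constant in (1) does not depend on the width, while ours is exponential in $\gamma$. We do not settle the case of unrestricted interactions. Nor do we adapt to the sparsity of an unknown graph with arbitrarily weak edges. The output is a parameter vector, and no sampler for $P_{\hat\theta}$ is claimed.

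### 2.4 Lower Bound

Restricting the width does not improve the rate once $n$ exceeds the squared degrees.

**Theorem 4.** *If $n\ge p\vee\max_iq_i^2$, then every estimator $\hat P$ satisfies*

$$
\sup_{\theta\text{ of width at most }1}\mathbb E\,\mathrm{TV}(\hat P,P_\theta)\ge c\sqrt{p/n}.
$$

*Proof.* See Section 3.4, which follows the argument of Devroye et al. (2020) and keeps track of the width.

For regular graphs and graphs of bounded degree, the condition on $n$ is of order $p$. Both sample sizes in the first paragraph of Remark 2 are thus optimal.

## 3 Proofs of main results

### 3.1 Proof of Theorem 1

Put $M_k(y)=(P_n^{(k)}-P)\Psi_{k,y}$. Conditionally on the other blocks, $5M_k(y)$ is a sum of $n$ independent centered variables. Each is bounded by $10L/n\le1$ and has variance at most $25L/n^2$. Since $e^u\le1+u+u^2$ on $[-1,1]$, we get $\mathbb Ee^{5M_k(y)}\le e^{25L/n}$. As $\mathbb EM_k(y)=0$, Jensen's inequality gives

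$$
\mathbb E\Lambda(5M_k)\le\log\sum_yP(y)\,\mathbb Ee^{5M_k(y)}\le25L/n .
$$

Hoeffding's lemma gives $\Lambda(5B)\le\frac{25}2\|B\|_\infty^2$. The functional $\Lambda$ is nonnegative and convex, so on $\mathcal G$ the divergence (2) is at most $\frac15\big(\sum_k\Lambda(5M_k)+\Lambda(5B)\big)$. Taking expectations proves the claim. ∎

### 3.2 Proof of Theorem 2

The first inequality follows from Pinsker's inequality. For the second, we may assume $n\ge e^{C_0\gamma}p$ with $C_0$ a large numerical constant, since the bound is otherwise trivial. The implicit constants below do not depend on $C_0$. We verify (3) with $L\lesssim p$, using Lemmas 5–8, which are stated at the end of this subsection.

By H1, $\sum_lJ_{il}^2\le\gamma^2$ for every $i$. Write

$$
s_i=x_i-\tanh h_i,\qquad w_i=\operatorname{sech}^2h_i .
$$

For a light vertex, define the linear part $U_i\in\mathcal F_i$ of the pilot error by

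$$
P[w_iU_ig]=P_n^{(1)}[s_ig]\qquad\text{for all }g\in\mathcal F_i.\tag{6}
$$

For a heavy vertex, put $U_i=0$. In both cases set

$$
V_i=f_i-h_i-U_i,\qquad D_i=\hat h_i-\varphi(h_i),\qquad \delta_i=\|f_i-h_i\|,\qquad \tau_i=\|U_i^2\|+\|V_i\|.
$$

Let $S=\sum_i\delta_i^2$ and $T=\sum_i\tau_i$. Primes denote the same quantities for block 2.

Let $\mathcal G$ be the event that $T\le1$, $T'\le1$, and all observations lie in $\Omega$. By H2 and Lemma 7(i), $\mathbb P(\mathcal G^c)\lesssim p/n$. The next three expansions are carried out on $\mathcal G$.

**Expansion of the couplings.** Fix a function $\chi:\mathbb R\to[0,1]$ that equals 1 on $[-2\gamma,2\gamma]$, vanishes outside $(-3\gamma,3\gamma)$, and has two derivatives bounded by $C$. For $e=(i,j)$, the functions

$$
a_e=h_i-J_ex_j,\qquad a_e'=h_j-J_ex_i
$$

depend on neither $x_i$ nor $x_j$. Define

$$
\lambda_e=\chi(a_e)\chi(a_e')\,e^{-a_ex_i-a_e'x_j-J_ex_ix_j},\qquad \nu_e(x)=\frac{\lambda_e(x)P(x)}{P\lambda_e}.
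$$

The density of $\nu_e$ with respect to $P$ is $O(1)$, and $|h_i|,|h_j|\le4\gamma$ on its support. The exponential cancels every term of $H_\theta$ that contains $x_i$ or $x_j$. Under $\nu_e$, these two spins are therefore uniform, independent of each other, and independent of the rest. In particular $F\mapsto F^e$ is a conditional expectation under $\nu_e$, so

$$
\nu_e[(F^e)^2]\le\nu_e[F^2]\lesssim\|F\|^2.\tag{7}
$$

Set $\Delta_e=(D_i)^e$, $\Delta_e'=(D_j')^e$ and

$$
\kappa_e=\lambda_ee^{-x_i\Delta_e-x_j\Delta_e'},\qquad \psi_e=x_ix_j\kappa_e.\tag{8}
$$

These functions are $O(1)$. On $\Omega$ we have $\kappa_e=e^{-J_ex_ix_j}\omega_e\gtrsim1$. Hence (4) reads

$$
\hat J_e=\varphi(J_e+\operatorname{artanh}z_e),\qquad z_e=\frac{P_n^{(3)}\psi_e}{P_n^{(3)}\kappa_e}\in[-1,1].
$$

Treating $|z_e|\le1/2$ and $|z_e|>1/2$ separately gives $\hat J_e-J_e=z_e+O(z_e^2)$. Let

$$
\bar z_e=\frac{P\psi_e}{P\kappa_e},\qquad\eta_e=|(P_n^{(3)}-P)\psi_e|+|(P_n^{(3)}-P)\kappa_e|.
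$$

Both denominators are $\gtrsim1$, and $|P_n^{(3)}\psi_e|\lesssim|\bar z_e|+\eta_e$. Therefore

$$
\hat J_e-J_e=\bar z_e+\frac{(P_n^{(3)}-P)\psi_e}{P\kappa_e}+O(\bar z_e^2+\eta_e^2).\tag{9}
$$

**Expansion of the conditional bias.** Averaging over the two uniform spins gives

$$
\bar z_e=\frac{\nu_e[\sinh\Delta_e\sinh\Delta_e']}{\nu_e[\cosh\Delta_e\cosh\Delta_e']}.
$$

Put $\alpha_e=\nu_e[\cosh\Delta_e]\ge1$ and $u_e=\sinh(\Delta_e)/\alpha_e$, and likewise with primes. By (7), Lemma 7(ii) and the Cauchy–Schwarz inequality, the numerator is $O(\delta_i\delta_j')$. The denominator is at least 1. It differs from $\alpha_e\alpha_e'$ by a covariance, which is also $O(\delta_i\delta_j')$. Thus

$$
\bar z_e=\nu_e[u_eu_e']+O(\delta_i^2\delta_j'^2),\qquad \bar z_e^2\lesssim\delta_i^2\delta_j'^2\lesssim\tau_i\tau_j'.
$$

Let $r_e=u_e-(U_i)^e$ and $r_e'=u_e'-(U_j')^e$. We have

$$
|u_e-\sinh\Delta_e|\lesssim\alpha_e-1\lesssim\delta_i^2,\qquad|\sinh\Delta_e-\Delta_e|\lesssim(D_i^2)^e,\qquad\Delta_e-(U_i)^e=(D_i-U_i)^e .
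$$

So (7) and Lemma 7(ii) yield $\nu_e[r_e^2]\lesssim\tau_i^2$, and similarly $\nu_e[r_e'^2]\lesssim\tau_j'^2$.

Now expand $u_eu_e'=(U_i)^eu_e'+r_e(U_j')^e+r_er_e'$. Since $u_e'$ and $r_e$ do not depend on $x_i,x_j$, we obtain

$$
\bar z_e=\nu_e[U_iu_e']+\nu_e[U_j'r_e]+O(\tau_i\tau_j').\tag{10}
$$

The remainders sum to $O(TT')$ on any graph.

**Expansion of the external fields.** Define

$$
\zeta_i=D_i-\cosh^2(\hat h_i)\big(\tanh\hat h_i-\tanh\varphi(h_i)\big).
$$

Taylor's formula at $\hat h_i$ gives $|\zeta_i|\lesssim D_i^2$. With $\bar x_j=P_n^{(4)}x_j$, formula (5) becomes

$$
\hat b_i-b_i=P_n^{(4)}[s_i\cosh^2\hat h_i+\zeta_i]-\sum_j(\hat J_{ij}-J_{ij})\bar x_j .
$$

Fix $y$, and put $c_e=y_iy_j-y_i\bar x_j-y_j\bar x_i$. These numbers lie in $[-3,3]$ and depend only on block 4. Then

$$
H_{\hat\theta}(y)-H_\theta(y)=\sum_ec_e(\hat J_e-J_e)+P_n^{(4)}\Psi_{4,y},\qquad\Psi_{4,y}=\sum_iy_i(s_i\cosh^2\hat h_i+\zeta_i).\tag{11}
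$$

**Control of the four averages.** Insert (9) and (10) into (11).

*Block 1.* Suppose $T'\le1$, so that $S'\le2$. Consider the linear form $\ell_i(f)=\sum_{j:e=(i,j)\in E}c_e\nu_e[fu_e']$ on $\mathcal F_i$. It depends only on blocks 2 and 4, and

$$
|\ell_i(f)|\lesssim\|f\|\sum_{j\sim i}\delta_j'\lesssim\sqrt{q_i}\,\|f\|.
$$

By Lemma 6, $\ell_i(f)=P[w_ifg_i]$ for some $g_i\in\mathcal F_i$ with $\|g_i\|^2+\mathcal E(g_i)\lesssim q_i$ and $\|g_i\|_\infty\lesssim q_i$. By (6),

$$
\sum_ec_e\nu_e[U_iu_e']=P_n^{(1)}\Psi_{1,y},\qquad\Psi_{1,y}=\sum_{i\text{ light}}s_ig_i .
$$

This function has mean zero and is $O(p)$. Lemma 5(i) gives $\|\Psi_{1,y}\|^2\lesssim p$.

*Block 2.* Suppose $T\le1$. The form $f\mapsto\sum_{i:e=(i,j)\in E}c_e\nu_e[fr_e]$ on $\mathcal F_j$ depends only on blocks 1 and 4, and is $O(T\|f\|)$. The same construction gives a mean-zero function $\Psi_{2,y}$ with the same bounds.

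*Block 3.* Take $\Psi_{3,y}=\sum_ec_e\psi_e/P\kappa_e$, which is $O(p)$. If $T,T'\le1$, Lemma 8 gives $\|\Psi_{3,y}\|^2\lesssim p$.

*Block 4.* The function $\Psi_{4,y}$ depends only on block 1 and is $O(d)$. By Lemma 6, $\mathcal E(\cosh^2\hat h_i)\lesssim\mathcal E(f_i)\lesssim1+\delta_i^2$. If $T\le1$, Lemmas 5(i) and 7(ii) give

$$
\|\Psi_{4,y}\|^2\lesssim d+S+T^2\lesssim p,\qquad|P\Psi_{4,y}|\lesssim S.
$$

In each case the condition imposed on $T,T'$ does not involve block $k$. We set $\Psi_{k,y}=0$ when it fails.

**Conclusion.** We have established (3) on $\mathcal G$ with $L\lesssim p$ and

$$
\|B\|_\infty\lesssim TT'+S+\sum_e\eta_e^2 .
$$

Conditionally on the pilots, the fourth moment of $\eta_e$ is $O(n^{-2})$. Hence $\mathbb E(\sum_e\eta_e^2)^2\lesssim(p/n)^2$. Since $2(TT')^2\le T^4+T'^4$, Lemma 7(i) gives $\mathbb E[\mathbf 1_{\mathcal G}\|B\|_\infty^2]\lesssim p/n$. Theorem 1 and the bound on $\mathbb P(\mathcal G^c)$ prove the risk bound. The running time is treated at the end of Appendix B. ∎

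We say that $F$ is *centered at $i$* if its conditional mean given $(x_l)_{l\ne i}$ is zero and it vanishes on $\{|h_i|>4\gamma\}$.

**Lemma 5.**

*(i) If each $g_i$ does not depend on $x_i$, then $\|\sum_is_ig_i\|^2\le8\gamma^2\sum_i(\|g_i\|^2+\mathcal E(g_i))$.*

*(ii) If each $F_i$ is centered at $i$, then $\|\partial_iF_i\|\lesssim\|F_i\|$ and $\|\sum_iF_i\|^2\lesssim\sum_i\mathcal E(F_i)$.*

**Lemma 6.** *Every $f\in\mathcal F_i$ satisfies*

$$
\mathcal E(f)\lesssim\|f\|^2,\qquad\|f\|_\infty^2\lesssim q_i\|f\|^2,\qquad\|f\|^2\lesssim P[w_if^2].
$$

**Lemma 7.**

*(i) $\mathbb P(T>1)+\mathbb E[(T^4+S^2)\mathbf 1_{T\le1}]\lesssim p/n$.*

*(ii) We have $|D_i|\le|f_i-h_i|\wedge10\gamma$, $\|D_i^2\|\lesssim\tau_i$ and $\mathcal E(D_i)\lesssim\delta_i^2$. On $\{|h_i|\le4\gamma\}$, $|D_i-U_i|\le|V_i|+U_i^2$. If $T\le1$, then $\delta_i^2\le2\tau_i$.*

**Lemma 8.** *If $T,T'\le1$ and $|c_e|\le1$ for all $e$, then $\|\sum_ec_e\psi_e\|^2\lesssim p$.*

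*Proof.* Appendix A treats Lemmas 5 and 6, Appendix B treats Lemma 7, and Appendix C treats Lemma 8.

### 3.3 Proof of Theorem 3

We may assume $n\ge2d^2$, so that no vertex is heavy. The matrix $J$ has operator norm at most $C\beta(1+t/\sqrt d)$ with probability at least $1-4e^{-t^2}$ (Vershynin, 2018, Corollary 4.4.8). Hence H1 fails with probability at most $4/n$.

For H2 we use a cavity argument, in the spirit of the local field bound of Chandrasekaran and Klivans (2025). Let $\nu$ be the Ising model obtained by deleting vertex $i$. Summing over $x_i$ gives

$$
P(|h_i|>\gamma)=\frac{\nu[\cosh(h_i)\mathbf 1_{|h_i|>\gamma}]}{\nu[\cosh h_i]}\le\nu[\cosh(h_i)\mathbf 1_{|h_i|>\gamma}].
$$

The measure $\nu$ is independent of row $i$ of $J$. For fixed $x$, the variable $h_i(x)$ is Gaussian with mean $b_i$ and variance at most $\beta^2$. By the Cauchy–Schwarz inequality,

$$
\mathbb E_JP(|h_i|>\gamma)\le2\exp\Big(2\beta^2-\frac{(\gamma-\beta)^2}{4\beta^2}\Big)\le n^{-4}
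$$

when $C_1$ is large. A union bound and Markov's inequality show that H2 fails with probability at most $1/n$. Apply Theorem 2 conditionally on $J$. ∎

### 3.4 Proof of Theorem 4

Let $\|\cdot\|_r$ be the $L^r$ norm under the uniform measure, $\rho_\theta$ the density of $P_\theta$ with respect to it, and $|\cdot|$ the Euclidean norm on $\mathbb R^p$.

A polynomial $Q$ of degree at most 2 satisfies $\|Q\|_r\le(r-1)\|Q\|_2$ for $r\ge2$ (O'Donnell, 2014, Theorem 9.21), and $\|H_\theta\|_2=|\theta|$. Expanding the exponential shows that $\|e^{8|H_\theta|}\|_1\le2$ on a ball $|\theta|\le c_0$. On this ball, $\|\rho_\theta\|_8+\|1/\rho_\theta\|_8\le C$.

For $v\in\mathbb R^p$ and $Q=H_v-P_\theta H_v$, Hölder's inequality gives

$$
\|Q\|_2^2\le(P_\theta Q^2)^{1/2}\|Q\|_4\|\rho_\theta^{-1/2}\|_4,\qquad P_\theta H_v^2\le C|v|^2 .
$$

Since $\|Q\|_2\ge|v|$, it follows that $c|v|^2\le\mathrm{Var}_{P_\theta}(H_v)\le C|v|^2$.

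Take $\theta$ and $\theta+v$ in the ball, and put $g=\rho_{\theta+v}-\rho_\theta$. Integration along the segment gives

$$
\mathrm{KL}(P_\theta\|P_{\theta+v})\le C|v|^2,\qquad(P_{\theta+v}-P_\theta)H_v\ge c|v|^2,\qquad\|g\|_4\le C|v|.
$$

Thus $\|g\|_2\ge c|v|$, and $\|g\|_1\ge\|g\|_2^3/\|g\|_4^2\ge c|v|$.

Now take $\theta\in\{-a,a\}^p$ with $a=c_1/\sqrt n$ and $c_1$ small. These parameters lie in the ball and have width at most 1. For neighbouring parameters, Pinsker's inequality bounds the total variation between the laws of the whole sample by $1/2$. By Assouad's lemma (Tsybakov, 2009, Theorem 2.12), every estimator of the signs has worst-case expected Hamming error at least $p/4$.

Let $\tilde\theta$ be the hypercube point whose distribution is nearest to $\hat P$ in total variation. Then

$$
\mathrm{TV}(\hat P,P_\theta)\ge\tfrac12\mathrm{TV}(P_{\tilde\theta},P_\theta)\ge c|\tilde\theta-\theta|\ge\frac{ca}{\sqrt p}\,\mathrm{Ham}(\tilde\theta,\theta).
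$$

Taking expectations proves the theorem. ∎

## Appendix A. Proof of Lemma 5 and Lemma 6

**Lemma 5.** Part (i) extends the variance computation of Chatterjee (2007) for pseudo-likelihood scores. We use the identities

$$
P[s_lF]=P[w_l\partial_lF],\qquad\partial_l(F\tilde F)=F\,\partial_l\tilde F+(\tilde F-2x_l\partial_l\tilde F)\,\partial_lF.\tag{12}
$$

For $l\ne i$, apply the first at $l$, expand the product, and apply the first again at $i$:

$$
P[s_ig_is_lg_l]=P[w_i\,\partial_lg_i\,\partial_i(w_lg_l)]+P[w_lg_l(g_i-2x_l\partial_lg_i)\partial_ls_i].
$$

The first two derivatives of $\tanh$ are bounded by 1. Therefore

$$
|\partial_i(w_lg_l)|\le|\partial_ig_l|+|J_{il}g_l|,\qquad|\partial_ls_i|\le|J_{il}|,\qquad|\partial_ls_i+J_{il}w_i|\le J_{il}^2 .
$$

With $t_{il}=|\partial_lg_i|+|J_{il}g_i|$, this gives

$$
P[s_ig_is_lg_l]\le-J_{il}P[w_ig_iw_lg_l]+3P[t_{il}t_{li}].
$$

By H1, the first terms sum to at most $\gamma\sum_i\|g_i\|^2$. The second terms sum to at most $6\sum_i(\mathcal E(g_i)+\gamma^2\|g_i\|^2)$. The diagonal terms satisfy $P[s_i^2g_i^2]\le\|g_i\|^2$. This proves (i).

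For (ii), we have $F_i=s_ig_i$ with $g_i=\partial_iF_i$. Both $F_i$ and $\partial_lF_i$ vanish where $|h_i|>6\gamma$. Elsewhere, each value of $x_i$ has conditional probability $\gtrsim1$. Hence $\|\partial_iF_i\|\lesssim\|F_i\|$ and $\|\partial_lg_i\|=\|\partial_i\partial_lF_i\|\lesssim\|\partial_lF_i\|$. Also $\|g_i\|^2\le\mathcal E(F_i)$. Now apply (i). ∎

**Lemma 6.** Write $f=v_0+\sum_lv_lx_l$, so that $\mathcal E(f)=\sum_{l\ge1}v_l^2$. By H2, $Pw_l\gtrsim1$. Then (12) and Lemma 5(i) give

$$
\mathcal E(f)\lesssim P\Big[f\sum_{l\ge1}v_ls_l\Big]\lesssim\|f\|\,\mathcal E(f)^{1/2},
$$

which is the first claim. The second follows from $\|f\|_\infty\le|Pf|+2\sum_{l\ge1}|v_l|$. Finally, splitting the integral over $\Omega$ and its complement,

$$
\|f\|^2\le\cosh^2(\gamma)P[w_if^2]+n^{-2}\|f\|_\infty^2 .
$$

The last term is at most $\|f\|^2/2$, because $n\ge e^{C_0\gamma}p$. ∎

## Appendix B. Proof of Lemma 7

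Write $P_n=P_n^{(1)}$, and let $X_1,\dots,X_n$ be the first block.

**Light vertices.** We omit the index $i$ where possible. Let $\Gamma(x)\in\mathbb R^q$ list a basis of $\mathcal F_i$ that is orthonormal for $P[wfg]$. By Lemma 6, $|\Gamma(x)|^2\lesssim q$.

The vectors $Z_t=s(X_t)\Gamma(X_t)$ are centered with identity covariance, and

$$
U(x)=\frac1n\sum_tZ_t^\top\Gamma(x).
$$

For fixed $x$, the summands are $O(q)$ and have variance $O(q)$. As $q\le n$, it follows that $\mathbb EU(x)^4\lesssim(q/n)^2$. At $x=X_t$, the $t$-th summand contributes $O(q/n)$ and the others are independent of $X_t$. Consequently

$$
\mathbb E\|U^2\|^2+\mathbb EP_nU^4\lesssim(q/n)^2.\tag{13}
$$

Put $Q_t=w(X_t)\Gamma(X_t)\Gamma(X_t)^\top-I$ and $\Xi=|n^{-2}\sum_{t,t'}Q_tZ_{t'}|$.

The diagonal terms of this sum are independent and have norm $O(q^{3/2})$. They are centered because $Q_t$ does not depend on spin $i$. Off-diagonal terms with different unordered index pairs are orthogonal, and $\mathbb E|Q_1Z_2|^2=\mathbb E\operatorname{tr}Q_1^2\lesssim q^2$. Hence

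$$
\mathbb E\,\Xi^2\lesssim(q/n)^3+(q/n)^2\lesssim(q/n)^2.\tag{14}
$$

Let $\mathcal A$ be the event that the block lies in $\Omega$ and that $P_ng^2\ge\|g\|^2/2$ for every light $i$ and every $g\in\mathcal F_i$.

We use the matrix Chernoff inequality (Tropp, 2012, Theorem 1.1). For i.i.d. positive semidefinite $q\times q$ matrices with mean $I$ and norm at most $L$, the average of $n$ terms has an eigenvalue below $1/2$ with probability at most $qe^{-n/(8L)}$. In an $L^2(P)$-orthonormal basis of $\mathcal F_i$, Lemma 6 gives $L\lesssim q_i\le n^{7/8}$. Using $e^{-u}\le8!\,u^{-8}$, we get

$$
\mathbb P(\mathcal A^c)\le1/n+2p\exp(-e^{-C\gamma}n^{1/8})\lesssim p/n .
$$

On $\mathcal A$, apply in turn strong convexity, the first-order condition for $f_i$, and Taylor's formula together with (6):

$$
\begin{aligned}
\operatorname{sech}^2(\gamma)P_nV^2&\le P_n[(G'(f_i)-G'(h_i+U))V]\\
&=P_n[(x_i-G'(h_i+U))V]\\
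&\le(P-P_n)[wUV]+P_n[U^2|V|]\\
&\le\Xi\,\|V\|+(P_nU^4)^{1/2}(P_nV^2)^{1/2}.
\end{aligned}
$$

Thus $\|V\|\lesssim\Xi+(P_nU^4)^{1/2}$ on $\mathcal A$. By (13), (14) and Minkowski's inequality,

$$
\mathbb E\Big[\mathbf 1_{\mathcal A}\Big(\sum_{i\text{ light}}\tau_i\Big)^2\Big]\lesssim(p/n)^2.\tag{15}
$$

**Heavy vertices.** By H3, $h_i$ is feasible. The excess population loss of $f_i$ is the integrated Bregman divergence

$$
P[G(f_i)-G(h_i)-G'(h_i)(f_i-h_i)]\gtrsim\delta_i^2 .
$$

It is at most $2Z$, where $Z=\sup_f|(P_n-P)[G(f)-x_if]|$ and the supremum is over the feasible $\ell_1$ ball.

The loss is 2-Lipschitz on $[-\gamma,\gamma]$ and vanishes at zero. Symmetrization, contraction and the maximal inequality for $q_i$ Rademacher averages give $\mathbb EZ\lesssim\sqrt{\log(2d)/n}$. The Efron–Stein inequality gives $\mathrm{Var}\,Z\lesssim1/n$. Hence $\mathbb E\delta_i^4\lesssim\log(2d)/n$.

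There are at most $2p/n^{7/8}\le2p^{1/8}$ heavy vertices, and $\tau_i=\delta_i$ for each. Therefore

$$
\mathbb E\Big(\sum_{i\text{ heavy}}\tau_i\Big)^4\lesssim\frac{\sqrt p\,\log(2d)}n\lesssim\frac pn.\tag{16}
$$

**Part (i).** Bounds (15), (16) and $\mathbb P(\mathcal A^c)\lesssim p/n$ imply $\mathbb E(T\wedge1)^4\lesssim p/n$. Moreover $S\le2\sum_i\|U_i^2\|+2T^2$, and the second moment of the first sum is $O((p/n)^2)$ by (13). This proves (i).

**Part (ii).** The first bound holds because $\varphi$ is bounded and 1-Lipschitz. It implies $|D_i|\le|U_i|+(|V_i|\wedge10\gamma)$, so $D_i^2\lesssim U_i^2+|V_i|$. Since $\varphi'$ is also 1-Lipschitz,

$$
|\partial_lD_i|\le|\partial_l(f_i-h_i)|+|J_{il}|\,|f_i-h_i| .
$$

Together with Lemma 6, this gives $\mathcal E(D_i)\lesssim\delta_i^2$.

Where $|h_i|\le4\gamma$, we have $\varphi'(h_i)=1$, and Taylor's formula gives the bound on $D_i-U_i$. Finally, $\delta_i^2\le2\|U_i^2\|+2\|V_i\|^2\le2\tau_i$ when $T\le1$. ∎

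**Running time.** On $\mathcal A$, Lemma 6 shows that the objective for a light vertex has Hessian between $e^{-C\gamma}q_i^{-1}I$ and $q_iI$ in the coefficient basis. A fixed polynomial number of gradient steps therefore approximates $f_i$ within $1/n$ in supremum norm. This changes $T$ by at most $d/n$. No accuracy is needed outside $\mathcal A$.

For a heavy vertex, an objective error of $n^{-1/2}$ leaves (16) unchanged, and projected gradient descent reaches it in polynomial time. Lemma 7 thus holds for the computed pilots, and Section 3.2 uses no other property of the minimizers. Evaluating each coordinate in (4) and (5) to accuracy $1/n$ adds at most $p/n$ to $\|B\|_\infty$.

## Appendix C. Proof of Lemma 8

Put $\sigma_e=x_ix_j\lambda_e$, $R_e=e^{-x_i\Delta_e}-1$ and $R_e'=e^{-x_j\Delta_e'}-1$. By (8),

$$
\psi_e=\sigma_e+\sigma_eR_e+\sigma_eR_e'+\sigma_eR_eR_e' .
$$

We bound the four resulting sums. Recall that $S,S'\le2$.

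Let $\xi(y,a)=\chi(a)e^{-ya}$ for $y=\pm1$. This function and its first two derivatives in $a$ are $O(1)$, and

$$
\sigma_e=x_ix_je^{-J_ex_ix_j}\,\xi(x_i,a_e)\,\xi(x_j,a_e').
$$

The factor $x_je^{-J_ex_ix_j}\xi(x_j,a_e')=x_je^{-x_jh_j}\chi(a_e')$ is centered at $j$. It remains so after multiplication by any function that does not depend on $x_j$. By symmetry, $\sigma_e$ is centered at both $i$ and $j$. For $l\notin e$ we have $|\partial_l\sigma_e|\lesssim|J_{il}|+|J_{jl}|$, so

$$
\sum_l\|\partial_l\sigma_e\|_\infty^2\lesssim1.\tag{17}
$$

**The terms $\sigma_e$.** Let $F_i=\sum_{j:e=(i,j)\in E}c_e\sigma_e$, which is centered at $i$. By Lemma 5(ii), it suffices to show $\mathcal E(F_i)\lesssim q_i$.

The summands of $F_i$ are centered at distinct vertices $j$. So Lemma 5(ii) and (17) give $\|\partial_iF_i\|^2\lesssim\|F_i\|^2\lesssim q_i$.

Now let $l\ne i$. The summand with $j=l$, if present, contributes $O(1)$ to $\partial_lF_i$. The squares of these contributions sum to $O(q_i)$. For $j\ne l$, Taylor's formula in $a_e'$ gives

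$$
\sigma_e(x^{(l)})-\sigma_e(x)=\sigma_{e,l}-2x_lJ_{jl}\mu_e+O(J_{jl}^2+|J_{il}J_{jl}|),
$$

where

$$
\begin{aligned}
\sigma_{e,l}&=x_ix_je^{-J_ex_ix_j}\big[\xi(x_i,a_e-2x_lJ_{il})-\xi(x_i,a_e)\big]\xi(x_j,a_e'),\\
\mu_e&=x_ix_je^{-J_ex_ix_j}\,\xi(x_i,a_e)\,\tfrac{\partial\xi}{\partial a}(x_j,a_e').
\end{aligned}
$$

The function $\sigma_{e,l}$ is centered at $j$ and is $O(|J_{il}|)$. For $k\notin\{i,j,l\}$, it satisfies $|\partial_k\sigma_{e,l}|\lesssim|J_{il}|(|J_{ik}|+|J_{jk}|)$. Hence $\mathcal E(\sigma_{e,l})\lesssim J_{il}^2$, and Lemma 5(ii) gives

$$
\sum_{l\ne i}\Big\|\sum_{j\ne l}c_e\sigma_{e,l}\Big\|^2\lesssim q_i\sum_lJ_{il}^2\lesssim q_i .
$$

The function $\mu_e$ is the same for every $l$, and $J_{ll}=0$. So H1 gives, pointwise,

$$
\sum_l\Big(\sum_jJ_{jl}c_e\mu_e\Big)^2\le\gamma^2\sum_j\mu_e^2\lesssim q_i .
$$

For the remainders, $\sum_l(\sum_{j\sim i}J_{jl}^2)^2\le\gamma^4q_i$ and $\sum_lJ_{il}^2(\sum_{j\sim i}|J_{jl}|)^2\le\gamma^4q_i$. Thus $\mathcal E(F_i)\lesssim q_i$, and $\|\sum_ec_e\sigma_e\|^2\lesssim p$.

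**The terms $\sigma_eR_e$ and $\sigma_eR_e'$.** The function $R_e$ does not depend on $x_j$, so $\sigma_eR_e$ is centered at $j$. We have $|R_e|+|\partial_iR_e|\lesssim|(D_i)^e|$, and $|\partial_lR_e|\lesssim|(\partial_lD_i)^e|$ for $l\notin e$.

Every $\partial_l(\sigma_eR_e)$ vanishes outside $\Omega_e=\{|a_e|,|a_e'|\le5\gamma\}$. On this set, the four values of $(x_i,x_j)$ have conditional probabilities $\gtrsim1$. Hence $\|\mathbf 1_{\Omega_e}F^e\|\lesssim\|F\|$ for every $F$. The product rule, (17) and Lemma 7(ii) now give

$$
\mathcal E(\sigma_eR_e)\lesssim\|D_i\|^2+\mathcal E(D_i)\lesssim\delta_i^2 .
$$

Group the edges by $j$. Lemma 5(ii) and the Cauchy–Schwarz inequality yield

$$
\Big\|\sum_ec_e\sigma_eR_e\Big\|^2\lesssim\sum_jq_j\sum_{i\sim j}\delta_i^2\le2pS\lesssim p .
$$

The terms $\sigma_eR_e'$ are treated in the same way, with the endpoints exchanged.

**The terms $\sigma_eR_eR_e'$.** We have $\Delta_e=D_i-x_j\partial_jD_i$ and $\Delta_e'=D_j'-x_i\partial_iD_j'$, and all these functions are $O(1)$. Thus

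$$
|\sigma_eR_eR_e'|\lesssim|D_iD_j'|+|\partial_jD_i|+|\partial_iD_j'| .
$$

The Cauchy–Schwarz inequality, over the edges and then in $L^2(P)$, gives

$$
\Big\|\sum_ec_e\sigma_eR_eR_e'\Big\|^2\lesssim m\Big(\Big\|\sum_iD_i^2\Big\|\,\Big\|\sum_jD_j'^2\Big\|+\sum_i\big(\mathcal E(D_i)+\mathcal E(D_i')\big)\Big).
$$

By Lemma 7(ii), the right-hand side is $O(m(TT'+S+S'))=O(p)$. ∎
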